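\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Quasiconformal Liouville theorem]{A quasiconformal Liouville theorem for complete manifolds with nonnegative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\ge4$ we find $K>1$ such that every $K$-quasiconformal immersion of a complete $n$-manifold with nonnegative scalar curvature into an arbitrary simply connected Riemannian $n$-manifold is injective. The omitted set has Hausdorff dimension at most $\frac{n-2}{2}+o(1)$ as $K\to1$. Conformal maps into the round sphere are the case treated by the Liouville theorem of Schoen and Yau.
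\end{abstract}
\maketitle

\section{Introduction}

The Liouville theorem of Schoen--Yau \cite{SY} is a basic link between scalar curvature and conformal geometry. It says that a conformal immersion of a complete $n$-manifold with nonnegative scalar curvature into $\mathbb S^n$, $n\ge3$, is injective and omits a set of Hausdorff dimension at most $\frac{n-2}2$. The wish to prove it in full generality led to the positive mass theorem with arbitrary ends; see \cite{SY,CL,LUY}. In turn, Bi--Zhu \cite{BZ} used it, together with \cite{Kar}, to show that spin manifolds attaining equality in the mass-capacity inequality are conformal to the complement of such a set in $\R^n$. In particular their homotopy groups vanish up to degree $n-1-\lfloor n/2\rfloor$. Bi \cite{Bi} removed the spin assumption.

These results use exact conformal flatness. A parallel theory needs much less. Zorich \cite{Z} proved that quasiconformal immersions of $\R^n$ into itself are injective for $n\geq3$, and Gromov \cite{G1} proved the same for maps from complete manifolds of finite volume into any simply connected manifold. However, those arguments require the source to be conformally parabolic, which fails for $\mathbb S^{n-2}\times\mathbb H^2$. Injectivity theorems for conformal maps into $\mathbb S^n$ under other hypotheses were given by Ma--Qing \cite{MQ}. In this paper we show that the Schoen--Yau theorem needs neither an exactly conformal map nor a spherical target. All manifolds in the statements are smooth, connected and without boundary.

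\begin{definition}
A smooth local diffeomorphism $f$ between Riemannian $n$-manifolds is a \emph{$K$-quasiconformal immersion} if
$$\max_{|e|=1}|df(e)|\le K\min_{|e|=1}|df(e)|$$
at every point. Two metrics on one manifold have \emph{distortion at most $K$} if the identity map between them is $K$-quasiconformal.
\end{definition}

\begin{theorem}\label{main}
Given $n\ge4$ and $\delta\in(0,\frac12)$, there is $K=K(n,\delta)>1$ with the following property. Let $(M^n,g)$ be complete with nonnegative scalar curvature, let $N^n$ be any Riemannian manifold, and let $f:M\to N$ be a $K$-quasiconformal immersion. Then $f$ lifts to an open embedding of $M$ into a connected covering space $\hat N$ of $N$, and
\begin{equation}\label{dim}
\dim_H(\hat N\setminus M)\le\frac{n-2}2+\delta .
\end{equation}
In particular, $f$ is injective if $N$ is simply connected. In general, $f$ is injective on $\pi_1$ and bijective on $\pi_i$ for $2\le i\le n-1-\lfloor n/2\rfloor$.
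\end{theorem}

The constant $K$ depends on neither manifold. No curvature bound other than $R_g\geq0$ is assumed, the target may be incomplete, and the size of $df$ is unrestricted. For $K=1$ we may let $\delta\to0$. To our knowledge even this case is new for general targets.

\begin{remark}\label{limits}
The proof is perturbative in $K$ and says nothing about large distortion. Injectivity rests on the inequality $\frac{n-2}{n-1}<\frac{n-2}{2}$, and we do not obtain it for $n=3$. In that dimension we prove \eqref{dim}, with $\hat N=N$, when $f$ is already known to be injective.
\end{remark}

Theorem \ref{main} makes the known structure theorems stable under $C^0$ perturbations of the conformal class, with a universal threshold. In both corollaries $n\ge4$ and $K=K(n,\delta)$.

\begin{corollary}\label{corA}
Let $(M^n,g_0)$ be locally conformally flat. Suppose that some complete metric with nonnegative scalar curvature has distortion at most $K$ with respect to $g_0$. Then the developing map of $g_0$ is injective and omits a set of dimension at most $\frac{n-2}2+\delta$.
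\end{corollary}

\begin{corollary}\label{corB}
Let $(M^n,g)$ be complete with nonnegative scalar curvature. Suppose that $g$ has distortion at most $K$ with respect to a possibly incomplete flat metric $\bar g$, one end of which is isometric to the exterior of a Euclidean ball. Then $(M,\bar g)$ is isometric to $\R^n\setminus S$, where $S$ is compact and $\dim_HS\le\frac{n-2}2+\delta$. Moreover $\pi_i(M)=0$ for $1\le i\le n-1-\lfloor n/2\rfloor$.
\end{corollary}

The equality case of the mass-capacity inequality in \cite{BZ,Bi} produces such a metric $\bar g$ with distortion one.

The difficulty is that the conformal Laplacian involves two derivatives of the conformal structure, and we control none. The $C^0$ theory of scalar curvature of Gromov \cite{G2} and Bamler \cite{Bam} does not apply directly, since the conformal factor is arbitrary. We use instead the gradient flow of the Einstein--Hilbert functional. This flow is ill posed as an initial value problem. We prescribe the conformal class at the initial time and the conformal factor at the final time, and solve it in the spaces of Koch--Lamm \cite{KL}. Such forward-backward boundary conditions were proposed in Euclidean gravity by Ross--Wiseman \cite{RW}. The flow shows that the conformal factor of $g$ is almost superharmonic at every scale where $f$ is injective. An induction on scales then yields injectivity. Its inductive step is a quantitative form of the Green function argument of \cite{SY}. The positive mass theorem is not used.

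\subsection*{Arrangements}
Section \ref{sec:gauge} constructs a good metric in a nearly Euclidean conformal class. Section \ref{sec:dim} estimates the omitted set, and Section \ref{sec:inj} proves injectivity over small balls. Section \ref{sec:proofs} completes the proofs. A linear estimate is postponed to Appendix \ref{app}.

\section{A conformal gauge}\label{sec:gauge}

In this section $n\ge3$ and constants depend only on $n$. Derivatives, norms and integrals are Euclidean unless otherwise indicated.

\begin{proposition}\label{gauge}
Let $\gamma_0$ be a smooth metric on $\R^n$, Euclidean outside a compact set, with $|\gamma_0-g_{euc}|\le\eps\le\eps_0(n)$. For each ball $B$ there is a smooth $\varphi>0$ with $\|\log\varphi\|_{BMO(\R^n)}\le C\eps$ such that $G=\varphi^{4/(n-2)}\gamma_0$ satisfies
\begin{equation}\label{form}
\int R_G\,\zeta^2\,d\mu_G\le C\eps\int|\nabla\zeta|_G^2\,d\mu_G\qquad\text{for all }\zeta\in C_c^\infty(B).
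\end{equation}
\end{proposition}

We normalize $\log\varphi$ to have mean zero on $B$. The John--Nirenberg inequality then gives, for each fixed $q$ and small $\eps$,
\begin{equation}\label{JN}
|B|^{-1/q}\|\varphi^{\pm1}-1\|_{L^q(B)}\le C_q\eps .
\end{equation}
Note that $|\nabla\zeta|_G^2d\mu_G$ and $d\mu_G$ equal $\varphi^2|\nabla\zeta|^2dx$ and $\varphi^{2n/(n-2)}dx$ up to factors $1+O(\eps)$.

\subsection{The forward-backward flow}
Put $Q_r=B_r(x)\times(0,r^2)$ and $Q_r^+=B_r(x)\times(r^2/2,r^2)$. For functions on $\R^n\times(0,1)$, with suprema over $x\in\R^n$ and $r\le1$, define
\begin{align*}
\|F\|_{Y}&=\sup\big(r^{-n/2}\|F\|_{L^2(Q_r)}+r^{2/(n+4)}\|F\|_{L^{n+4}(Q_r^+)}\big),\\
\|F\|_{Y_0}&=\sup\big(r^{-n}\|F\|_{L^1(Q_r)}+r^{4/(n+4)}\|F\|_{L^{(n+4)/2}(Q_r^+)}\big).
\end{align*}
By \cite[Sections 2 and 4]{KL}, the solution of $(\partial_t-\Delta)h=\Div F_1+F_0$ with $h(0)=h_0$ satisfies
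\begin{equation}\label{fwd}
\|h\|_\infty+\|\nabla h\|_Y\le C\big(\|h_0\|_\infty+\|F_1\|_Y+\|F_0\|_{Y_0}\big).
\end{equation}
Put $b=n-2$. We show in Appendix \ref{app} that the solution of $(\partial_t+b\Delta)w=\Div F_1+F_0$ with $w(1)=0$ satisfies
\begin{equation}\label{bwd}
\|w(0)\|_{BMO}+\|\nabla w\|_Y\le C\big(\|F_1\|_Y+\|F_0\|_{Y_0}\big).
\end{equation}

Let $V^k=\gamma^{ij}\Gamma^k_{ij}(\gamma)$ be the DeTurck vector field. Consider the system
\begin{equation}\label{sys}
\begin{aligned}
\partial_t\gamma&=-2\Ric_\gamma+\mathcal L_V\gamma-2b\,dw\otimes dw, &\gamma(0)&=\gamma_0,\\
\partial_tw&=-b\Delta_\gamma w+\tfrac12R_\gamma-\tfrac{(n-1)b}2|dw|_\gamma^2+Vw,& w(1)&=0.
\end{aligned}
\end{equation}
Set $G=e^{2w}\gamma$ and $\Ein=\Ric_G-\frac12R_GG$. Since
$$\Ric_G=\Ric_\gamma-b(\nabla_\gamma^2w-dw\otimes dw)-(\Delta_\gamma w+b|dw|_\gamma^2)\gamma,$$
the system implies
\begin{equation}\label{EH}
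\partial_tG=-2e^{2w}\Ein+\mathcal L_XG,\qquad X=V-b\nabla^\gamma w.
\end{equation}
Write $h=\gamma-g_{euc}$ and $P=|\nabla h|+|\nabla w|$.

\begin{lemma}\label{exist}
System \eqref{sys} has a solution on $\R^n\times[0,1]$, bounded with all its derivatives, such that $\|h\|_\infty+\|P\|_Y+\|w(0)\|_{BMO}\le C\eps$.
\end{lemma}
\begin{proof}
The system has the form
\begin{equation}\label{divform}
\begin{aligned}
(\partial_t-\Delta)h&=\Div(h*\nabla h)+F_0,\\
(\partial_t+b\Delta)w&=\Div\big(\ell(\nabla h)+h*\nabla h+h*\nabla w\big)+F_0'.
\end{aligned}
\end{equation}
Here $\ell$ is linear with constant coefficients, $F_0,F_0'$ are quadratic forms in $(\nabla h,\nabla w)$, and the remaining coefficients are analytic in $h$. By \eqref{fwd} and \eqref{bwd}, Duhamel's formula turns this into an analytic equation for $(h,\nabla w)$ in the norm $\|h\|_\infty+\|\nabla h\|_Y+\|\nabla w\|_Y$. Its linearization at zero is triangular and invertible. The implicit function theorem gives a solution with the stated bounds, depending smoothly on $h_0\in L^\infty$.

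The solution map commutes with translations, and the translates of $h_0$ form a smooth family in $L^\infty$. So all spatial derivatives of $(h,\nabla w)$ lie in the same spaces. By Sobolev embedding and the second equation, $\partial_tw$ and its spatial derivatives lie in $L^1_tL^\infty_x$ on unit cylinders, uniformly in the center. As $w(1)=0$, all spatial derivatives of $w$ are bounded. The equations then bound the time derivatives.
\end{proof}

\subsection{A weighted energy estimate}
Put $\omega=e^{bw}$.

\begin{lemma}\label{weighted}
If $\partial_t\xi=b\Delta\xi$ with $\xi(0)\in C_c^\infty$, then
$$\sup_t\int\omega\xi^2+\iint\omega|\nabla\xi|^2+\eps^{-2}\iint\omega P^2\xi^2\le C\int\omega(0)\xi(0)^2.$$
\end{lemma}
\begin{proof}
Let $I$ be the sum of the first two terms, $J=\iint\omega P^2\xi^2$, and $I_0=\int\omega(0)\xi(0)^2$. We have
$$\frac d{dt}\int\omega\xi^2=-2b\int\omega|\nabla\xi|^2+\int\xi^2(\partial_t+b\Delta)\omega.$$
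By \eqref{divform}, $(\partial_t+b\Delta)\omega=\Div O(\omega P)+O(\omega P^2)$. Hence $I\le C(I_0+J)$. Similarly, with $\Xi=|\nabla\xi|+P|\xi|$,
$$\partial_t(\omega\xi^2)=\Div O(\omega|\xi|\Xi)+O(\omega\Xi^2),\qquad|\nabla(\omega\xi^2)|\le C\omega|\xi|\Xi.$$
Let $\Lambda$ be the supremum of $\iint\nu\omega\xi^2$ over $\nu\ge0$ with $\|\nu\|_{Y_0}\le1$. It is finite because $\xi$ has Gaussian decay. Given such a $\nu$, solve $(\partial_t-\Delta)\beta=\nu$ with $\beta(0)=0$. By \eqref{fwd}, $\|\beta\|_\infty+\||\nabla\beta|^2\|_{Y_0}\le C$. Integration by parts gives
$$\iint\nu\omega\xi^2\le C(I+J)+C\iint|\nabla\beta|\,\omega|\xi|\Xi\le C(I+J)+C\sqrt{\Lambda(I+J)}.$$
Thus $\Lambda\le C(I+J)$. Since $J\le C\eps^2\Lambda$, the lemma follows for small $\eps$.
\end{proof}

\subsection{Proof of Proposition \ref{gauge}}
\begin{proof}
After scaling, $B$ has radius $\sqrt\eps$. Take $\varphi=e^{bw(0)/2}$. For a rapidly decreasing function $\psi(x,t)$, equation \eqref{EH}, the first variation of $R\,d\mu$ and the Bianchi identity give
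\begin{multline*}
\frac d{dt}\int R_G\psi\,d\mu_G=\int\Big(2e^{2w}|\Ein|_G^2\psi+2\Ein(\nabla^Ge^{2w},\nabla^G\psi)\\
+R_G\big(\partial_t\psi-be^{2w}\Delta_G\psi-X\psi\big)\Big)d\mu_G .
\end{multline*}
Let $\zeta_t$ solve $\partial_t\zeta_t=b\Delta\zeta_t$ with $\zeta_0=\zeta$. Choose $\psi=\xi^2$ with $\xi=(1-t)\zeta_t$. Then
$$\partial_t\psi-be^{2w}\Delta_G\psi-X\psi=\xi\,O\big(\eps|\nabla^2\zeta_t|+P|\nabla\zeta_t|+|\zeta_t|\big)-2b|\nabla\xi|_\gamma^2.$$
We have $R_G\,d\mu_G=\bar R\,\omega\,d\mu_\gamma$, where $\bar R=e^{2w}R_G$ satisfies $|\bar R|\le C|\Ein|$. The first term of the integrand is at least $c\,\omega|\Ein|^2\xi^2dx$. By Young's inequality it absorbs the curvature in all other terms except $\bar R|\nabla\xi|_\gamma^2$. There we use $\bar R=\Div O(P)+O(P^2)$ and integrate by parts. Since $\xi(1)=0$, we obtain
\begin{align*}
\int R_G\zeta^2d\mu_G\Big|_{t=0}&\le C\iint\omega\big(\eps^2|\nabla^2\zeta_t|^2+P|\nabla\zeta_t||\nabla^2\zeta_t|+P^2|\nabla\zeta_t|^2+\zeta_t^2\big)\\
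&\le C\int\varphi^2\big(\eps|\nabla\zeta|^2+\zeta^2\big),
\end{align*}
by Lemma \ref{weighted} applied to $\zeta_t$ and its first derivatives. Finally $\int\varphi^2\zeta^2\le C\eps\int\varphi^2|\nabla\zeta|^2$, by \eqref{JN} and the H\"older and Sobolev inequalities on $B$.
\end{proof}

\section{The omitted set}\label{sec:dim}

Let $(M,g)$ be complete with $R_g\ge0$, and let $f:M\to N$ be a $K$-quasiconformal immersion. Given $\eps>0$, suppose that $K$ is close enough to one. Then a small normal ball about any point of $N$, rescaled to be $B_2\subset\R^n$, gives the following setting.

\medskip
\noindent$(*)$\quad The preimage $U\subset M$ of the ball has a local diffeomorphism $F:U\to B_2$. On $U$ we have $g=u_0^{4/(n-2)}\gamma$ with $|\gamma-F^*g_{euc}|\le\eps$. Bounded closed subsets of $M$ meet the preimages of compact subsets of $B_2$ in compact sets.
\medskip

\subsection{The basic inequality}
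Fix $x_0\in U$. For $D\ge1/\eps$ put
$$\varpi=\min\{1,(2-d_g(x_0,\cdot)/D)_+\},\qquad u=u_0\,\varpi^{-(n-2)/2}\in(0,\infty].$$
Thus $u=\infty$ outside a bounded subset of $M$. Dividing lengths in $\R^n$ by $r$ and $u$ by $T$ has the effect of dividing $D$ by $rT^{2/(n-2)}$.

\begin{lemma}\label{basic}
Let $\Omega\subset U$ be an open set on which $F$ is injective, identified with its image. Let $A\subset\Omega$ be a compact subset of a ball $B$. There are $\varphi$ and $G$ as in Proposition \ref{gauge} such that $v=u/\varphi$ and $y=\log v$ satisfy
\begin{equation}\label{C}
\int\zeta^2|\nabla y|^2\le2\int\zeta\langle\nabla\zeta,\nabla y\rangle+C\eps\int|\nabla\zeta|^2+\frac CD\int\zeta^2v^{\frac4{n-2}}
\end{equation}
for all Lipschitz $\zeta=O(\varpi)$ supported in $A$. Norms and integrals in \eqref{C} refer to $G$.
\end{lemma}
\begin{proof}
Extend $\gamma$ from a neighborhood of $A$ to $\R^n$ by a cutoff and apply Proposition \ref{gauge}. Near $A$ we have $g=v_0^{4/(n-2)}G$ with $v_0=u_0/\varphi$, so $\frac{4(n-1)}{n-2}\Delta_Gv_0\le R_Gv_0$. Multiply by $\zeta^2/v_0$, integrate and use \eqref{form}. In $L^2(G)$ this gives
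$$\|\zeta\nabla\log v_0-\nabla\zeta\|\le(1+C\eps)\|\nabla\zeta\|.$$
Since $|\nabla\varpi|_g\le1/D$, we have $|\nabla y-\nabla\log v_0|_G\le Cv^{2/(n-2)}/D$. Apply the triangle inequality and square.
\end{proof}

We fix exponents $1<p_0<2<p_1<p<p_2=np_0/(n-p_0)$. The following lemma is a standard form of Moser's argument.

\begin{lemma}\label{moser}
Let $H\ge1$ be Lipschitz on $B_{\rho_1}$, and let $0<\rho_0<\rho_1$. Suppose that $H\le C_1$ on a subset of $B_{\rho_0}$ of measure at least $1/C_1$, and that
\begin{equation}\label{cacc}
\|H^{j-1}\nabla H\|_{L^{p_0}(B_\rho)}\le\frac{C_1}{\rho'-\rho}\|H^j\|_{L^{p_1}(B_{\rho'})}
\end{equation}
for all $j\in[0,1]$ and $\rho_0\le\rho<\rho'\le\rho_1$. Then the norms of $H$ in $W^{1,p_0}(B_{\rho_0})$ and $L^{p_2}(B_{\rho_0})$ are bounded in terms of $n$, $C_1$, the radii and the exponents.
\end{lemma}
\begin{proof}
The case $j=0$ and the Poincar\'e inequality bound $\log H$ in $L^1$ on smaller balls. For $j>0$, the Sobolev inequality and finite iteration give
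$$\|H\|_{L^{p_2}(B_\rho)}\le\big(C(\rho'-\rho)^{-C}\big)^{1/q}\|H\|_{L^q(B_{\rho'})}\qquad(0<q\le1).$$
The Bombieri--Giusti lemma \cite{BG}, \cite[Lemma 2.2.6]{SC} says that these two facts bound $H$ in $L^{p_2}$ on smaller balls. The case $j=1$ then bounds the gradient.
\end{proof}

\subsection{The dimension estimate}

\begin{proposition}\label{thin}
Let $n\ge3$, $\delta\in(0,\frac12)$ and $\eps\le\eps(n,\delta)$ in $(*)$. Let $B\subset B_2$ be a ball, and let $\Omega$ be a component of $F^{-1}(B)$ on which $F$ is injective. Then $\dim_H(B\setminus F(\Omega))\le\alpha:=\frac{n-2}2+\delta$.
\end{proposition}
\begin{proof}
Choose $\sigma<\frac12$ and $p_0<2$ so close to these limits that
$$\theta:=\frac2{\sigma(n-2)}<p_2,\qquad 0<e:=\frac{n-\alpha}{p_0}-1<\frac1\theta .$$
Identify $\Omega$ with its image. Take concentric balls $B'\Subset B''\Subset B$ with $B'$ meeting $\Omega$. In this proof $C$ may depend on these balls and on $g$, but not on the integer $k$ below.

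Apply Lemma \ref{basic} with $A=\Omega\cap\overline{B''}\cap\{d_g(x_0,\cdot)\le2D\}$, obtaining $\varphi_k$ and $v$. Here $D=D(k)\ge k$ is large. Put $H_k=\min\{1+v,k\}^\sigma$, extended by $k^\sigma$ outside $\Omega$. For $j\in[0,1]$ and a cutoff function $\vartheta$, insert
$$\zeta=\vartheta\,\Gamma,\qquad\Gamma=H_k^j\min\{1,k/(1+v)\}^2$$
in \eqref{C}. We have $-2\le d\log\Gamma/dy\le\sigma<\frac12$. So the terms containing $\zeta^2|\nabla y|^2$ on the right can be absorbed if $\eps$ is small in terms of $n$ and $\sigma$. Also $\Gamma^2v^{4/(n-2)}$ is bounded in terms of $k$, so the last term is at most one for large $D$. By \eqref{JN} and H\"older's inequality, $H_k$ satisfies \eqref{cacc}. On half of a fixed ball in $\Omega\cap B'$ we have $H_k\le C$. By Lemma \ref{moser}, the $H_k$ are bounded in $W^{1,p_0}(B')$.

Along a subsequence, $H_k\to H\in W^{1,p_0}(B')$ in $L^1$, and $\log\varphi_k\rightharpoonup\log\varphi$ weakly in $L^2_{loc}$, with $\|\log\varphi\|_{BMO}\le C(n)\eps$. On compact subsets of $\Omega\cap B'$ we have $u_0\le\varphi_kH_k^{1/\sigma}$ outside sets whose measure tends to zero. Taking logarithms and passing to the limit gives
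$$\lambda:=u_0^{\frac2{n-2}}\mathbf 1_\Omega\le\varphi^{\frac2{n-2}}H^\theta\quad\text{a.e. in }B'.$$
In particular $\lambda\in L^1(B')$.

For $\mathcal H^\alpha$-almost every $x\in B'$ we have $\int_{B_r(x)}|\nabla H|^{p_0}=O(r^\alpha)$. At such a point, the Sobolev--Poincar\'e inequality on dyadic balls shows that the $L^{p_2}$-mean of $H$ over $B_r(x)$ is $O(r^{-e})$. Each fixed $L^q$-mean of $\varphi$ is $O(r^{-C(n)\eps})$ by the John--Nirenberg inequality. As $e\theta<1$, for small $\eps$ we get
\begin{equation}\label{sum}
\sum_{r=2^{-i}}r^{1-n}\int_{B_r(x)\cap B'}\lambda<\infty .
\end{equation}

It remains to see that \eqref{sum} forces $x\in\Omega$. Extend $\rho_k=\min\{d_g(x_0,\cdot),k\}$ by $k$ outside $\Omega$. By $(*)$ it is locally Lipschitz on $B$ and equals $k$ near $B\setminus\Omega$. Also $|\nabla\rho_k|\le2\lambda$. The Poincar\'e inequality bounds $\int_{B'}\rho_k$ independently of $k$. Together with \eqref{sum}, it then bounds $\rho_k(x)$ independently of $k$. Hence $x\in\Omega$. Now let $B'$ exhaust $B$.
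\end{proof}

\section{Injectivity}\label{sec:inj}

From now on $n\ge4$. This section proves the following statement.

\begin{proposition}\label{local}
There are $\eps(n),c(n)>0$ such that in the setting $(*)$, with $\eps\le\eps(n)$, the map $F$ is injective on every component of $F^{-1}(B_{c(n)})$.
\end{proposition}

A \emph{Riemann domain} is a possibly disconnected manifold $X$ with a local diffeomorphism $F:X\to\R^n$ and the induced flat metric. A \emph{lifted ball} is an open set that $F$ maps bijectively onto a Euclidean ball. We fix $p_0,p_1,p$ in terms of $n$ and put
\begin{equation}\label{const}
a=\frac{n-2}{n-1},\qquad m=20n^2,\qquad s=L^{-\frac25(n-2)},\qquad\eta=L^{-2n^2}.
\end{equation}
Constants $C,c$ depend only on $n$. The number $L$ is chosen large in terms of $n$, and then $\eps\le\eta$ is chosen small. The exponent of $s$ is picked so that
\begin{equation}\label{room}
s^{1/a}\le L^{-6/5}\qquad\text{and}\qquad L^{-\frac{n-2}2}s^{-1}\le L^{-1/5}.
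\end{equation}

\subsection{A quantitative flat Liouville theorem}

\begin{lemma}\label{flat}
Let $X$ be a Riemann domain and $W:X\to[0,1]$ a smooth function with $|\nabla W|\le C$ and $\Delta W\le L^{-6}s$. Suppose that each point with $W<1$ is the center of a lifted unit ball. Then $F$ is injective on each component of $\{W<s\}\cap F^{-1}(B)$, for every ball $B$ of radius $100L$. It suffices that the hypotheses hold over the concentric ball of radius $2L^3$.
\end{lemma}
\begin{proof}
Center $B$ at the origin and restrict $X$ to $\{|F|<2L^3\}$. Let $b_t$ be Brownian motion on $X$, killed when it leaves $X$. Let $\mathcal G$ be the Dirichlet Green function, normalized to behave like $r^{2-n}$ at its pole. Fix $x$ over $B$ with $W(x)<s$, and put
$$d=|F-F(x)|,\qquad q=d^{n-2}\mathcal G(x,\cdot).$$
The function $q$ is continuous, equals $1$ at $x$, and vanishes at the other points of the fiber of $x$. As $F(b_t)$ is a killed Euclidean Brownian motion, comparing occupation measures gives
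\begin{equation}\label{sheets}
\sum_{y\in F^{-1}(z)}q(y)\le1\qquad\text{for every }z.
\end{equation}
The lifetime of $b_t$ has expectation at most $CL^6$. So, for $E=\{W\ge\frac12\}$, optional stopping gives
\begin{equation}\label{hit}
\mathbb P^y(b_t\text{ hits }E)\le C(W(y)+s).
\end{equation}

\emph{Step 1: a gradient estimate.} After an inversion centered at $F(x)$, the function $q$ is harmonic. The $a$-th power of the length of a harmonic gradient is subharmonic \cite{SW}. Transforming back, we find that
$$\Phi=(d^{3-n}|\nabla q|)^a=|d\,\nabla\mathcal G+(n-2)\mathcal G\nabla d|^a$$
is subharmonic off the fiber of $x$. It is bounded near the points of that fiber. On $\{W\le\frac12,\ |F|\le L^3\}$, outside a ball of fixed radius about $x$, we have $|\nabla\mathcal G|\le C\mathcal G$ and $\mathcal G\le C(1+d)^{2-n}$. Hence there
$$\Phi\le C\big((1+d)\mathcal G\big)^a\le C(1+d)^{(3-n)a}.$$

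Take $y$ with $W(y)<\frac12$ and $|F(y)|<L^2$, and put $\ell=1+d(y)$. Let $\tau$ be the first time $b_t$ reaches $E$ or $\{|F|=L^3\}$. Then $\Phi(y)\le\mathbb E^y\Phi(b_\tau)$. Let $E'=E\cap\{d\le d(y)/2\}$ if $d(y)\geq1$, and $E'=\emptyset$ otherwise. At a stopping point in $E\setminus E'$ we have $\Phi\le C\ell^{(3-n)a}$. At one in $E'$ we have
$$\Phi\le C(\ell\,\mathcal G)^a\le C\ell^{(3-n)a}\big(1+\ell^{n-2}\mathcal G(x,\cdot)\big).$$
Let $\tau'$ be the hitting time of $E'$. The symmetry of the Green functions of $X$ and $X\setminus E'$, together with \eqref{hit}, gives
$$\mathbb E^y\mathcal G(x,b_{\tau'})=\mathbb E^x\mathcal G(y,b_{\tau'})\le C\ell^{2-n}s.$$
Therefore $\Phi(y)\le C\ell^{(3-n)a}(W(y)+s)+CL^{3(3-n)a}$, and so
$$|\nabla q|\le C(W+s)^{1/a}+C(d/L^3)^{n-3}.$$
By \eqref{room}, for each fixed $A$ we get $|\nabla q|\le C_AL^{-6/5}$ on the set $\mathcal A=\{W\le As,\ |F|\le AL\}$.

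\emph{Step 2: conclusion.} Start $b_t$ at a point $y$ over $B$ with $W(y)<s$. It stays in $\mathcal A$ until time $L^2$ with probability at least $1-C/A$. Note that $|\Delta q|\le C|\nabla q|/d$ and $\mathbb E^y\int_0^{L^2}d(b_t)^{-1}dt\le CL$. By It\^o's formula, $|q(b_{L^2})-q(y)|<\frac1{10}$ with probability at least $1-C/A-C_AL^{-1/5}$.

Suppose that the component of $x$ contains another point of its fiber. Then it contains a point $y$ with $q(y)=\frac12$. The Euclidean Gaussian laws at time $L^2$ started from $F(x)$ and $F(y)$ have a common part of mass at least $c(n)$. Choose $A$, and then $L$, large. It follows that some point of $\R^n$ has one preimage with $q>\frac9{10}$ and another with $\frac25<q<\frac35$. This contradicts \eqref{sheets}.
\end{proof}

\subsection{Estimates on a lifted ball}
Here we work after rescaling, and assume $D\ge1/\eps$. Let $\Omega\subset U$ be an open set that $F$ identifies with a subset of $B_{10}$, and set $u=\infty$ outside $\Omega$. Let $\chi:B_{10}\to[0,1]$ be locally Lipschitz with support in $\Omega$. Define the \emph{defect} and the function $\psi$ by
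$$\mathfrak d=\big(|\nabla\chi|+\chi\mathbf 1_{\{\chi<1\}}\big)u^{-m},\qquad\psi=1-\chi^2(1+u)^{-2m}.$$
A small defect means that $\chi$ only cuts where $u$ is large. The function $\psi$ is a truncation of $2mu$, extended across the region that has been cut out.

\begin{lemma}\label{ball}
Suppose that $\|\mathfrak d\|_{L^p(B_{10})}\le\eta$.
\begin{itemize}
\item[(a)] $\int\psi\,\Delta\vartheta\le C\eta\|\vartheta\|_{C^2}$ for all nonnegative $\vartheta\in C_c^2(B_6)$.
\item[(b)] If $\int_{B_1}\psi\ge cs$, then $\|\chi u^{-m}\|_{L^p(B_1)}\le Cs^{-m}$.
\item[(c)] If $\chi=1$ and $u\le t_0$ on a ball of radius at least $\kappa$ in $B_1$, then $\int_{B_1}\psi\le C\eta+o(1)$ as $t_0\to0$. The term $o(1)$ depends only on $n,\kappa,t_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Apply Lemma \ref{basic} with $A=\supp\chi\cap\overline{B_9}$. For $t\in(0,1]$ and $j\in[0,1]$ put
$$Z=t^m\chi v^{-m},\qquad H=1+Z,\qquad\Gamma=Z(1+Z)^{j-1}.$$
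Then $\nabla Z=-mZ\nabla y+\mathcal E$, where $\mathcal E=t^mv^{-m}\nabla\chi$ has $\|\varphi\mathcal E\|_{L^2}\le C\eta$ by \eqref{JN}. As a function of $Z$, we have $0\le\Gamma'\le1$ and $Z\Gamma'\le\Gamma$. Also $\Gamma^2v^{4/(n-2)}\le H^{2j}$. Insert $\zeta=\vartheta\Gamma$ in \eqref{C}, with $\vartheta$ a cutoff function. The term $-mZ\Gamma'\nabla y$ of $\nabla\Gamma$ has the favorable sign in the first integral on the right, and is absorbed in the second as $\eps m^2$ is small. We get
\begin{equation}\label{energy}
\int\vartheta^2\Gamma^2|\nabla y|_G^2\,d\mu_G\le C\int H^{2j}\big(|\nabla\vartheta|_G^2+\vartheta^2\big)d\mu_G+C\eta^2 .
\end{equation}
Since $H^{j-1}|\nabla H|\le m\Gamma|\nabla y|+|\mathcal E|$, the function $H$ satisfies \eqref{cacc} on $B_8$. The case $t=1$, $j=0$ of \eqref{energy} also gives
\begin{equation}\label{energy0}
\int_{B_7}\chi^2(1+v)^{-2m}|\nabla y|_G^2\,d\mu_G\le C.
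\end{equation}

(a) Put $\Upsilon=(1+v)^{-2m}$ and $k=-d\Upsilon/dy=2mv(1+v)^{-2m-1}$. Then $-Ck\le dk/dy\le k$. Insert $\zeta=\chi\sqrt{\vartheta k}$ in \eqref{C}. Using \eqref{energy0} and $|\nabla\sqrt\vartheta|^2\le C\|\vartheta\|_{C^2}$, we find
$$\int\langle\nabla\Upsilon,\nabla(\vartheta\chi^2)\rangle_G\,d\mu_G\le C\eps\|\vartheta\|_{C^2}.$$
Moving $\chi^2$ from $\vartheta$ to $\Upsilon$ costs $C\eta\|\vartheta\|_{C^2}$, by the defect bound and \eqref{energy0}. The function $\chi^2\Upsilon$ has bounded $G$-energy on $B_7$. So by \eqref{JN}, replacing $G$ by the Euclidean metric costs $C\eps\|\vartheta\|_{C^2}$. Finally $|\chi^2\Upsilon-(1-\psi)|\le C|\log\varphi|$, which is $O(\eps)$ in $L^1$. This proves (a). It also shows that the mollification $\psi_\tau$ at scale $\tau<1$ satisfies
$$\|\psi-\psi_\tau\|_{L^1(B_5)}\le C(\tau+\eta).$$

(b) Take $\tau=s^2$. By (a), $\Delta\psi_\tau\le C\eta\tau^{-n-2}\le Cs^2$ on $B_5$. The mean value inequality on balls of radius $3$ gives $\psi_\tau\ge cs$ on $B_1$. Hence $\psi\ge cs$ on three quarters of $B_1$. At points of this set where $\chi=1$ we have $u\ge cs$. Where $\chi<1$ we have $\chi u^{-m}\le1$ outside a set of measure at most $\eta$. So for $t=s$ we have $H\le C$ on half of $B_1$. Lemma \ref{moser} bounds $H$ in $L^{p_2}(B_1)$, and \eqref{JN} gives (b).

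(c) Take $t=1$. The case $j=0$ of \eqref{cacc} bounds $\nabla\log H$ in $L^1(B_1)$. On half of the given ball we have $Z\ge(c_\kappa/t_0)^m$. By the Poincar\'e inequality, $Z\to\infty$ in measure on $B_1$ as $t_0\to0$, at a rate depending only on $n$ and $\kappa$. Outside a further set of measure $C\eta$ we have $\varphi\le2$ and $\mathfrak d\le1$. At the remaining points $\chi u^{-m}$ is large, so $\chi=1$ and $u=o(1)$.
\end{proof}

\subsection{Induction on scales}
Return to the setting $(*)$. Let $T\ge1$ and $D\ge T^{2/(n-2)}/\eps$. We use scales $r_0<r_1<\dots<r_*=L^{-5}$ and levels $T_l$ given by
$$r_{l+1}=Lr_l,\qquad T_l=T\,r_l^{-\frac{n-2}2}.$$
The \emph{units of generation $l$} are those in which $r_l=T_l=1$. In these units $D\ge1/\eps$, so Lemma \ref{ball} is available at every scale.

We construct Riemann domains $X_l$, open sets $U_l\subset U$ embedded in $X_l$ compatibly with $F$, and locally Lipschitz functions $\chi_l:X_l\to[0,1]$ with the following properties.
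\begin{itemize}
\item[(i)] The support of $\chi_l$ lies in $U_l$ and is compact over compact sets. Each of its points is the center of a lifted ball of radius $20r_l$ in $X_l$.
\item[(ii)] On every lifted ball of radius $10r_l$, the defect of $\chi_l$ has $L^p$ norm at most $\eta$, in the units of generation $l$.
\end{itemize}
One should think of $X_l$ as $U$ with its holes at scales below $r_l$ filled in. Generation $l$ is constructed over $B_{R_l}$, where $R_0=1$ and $R_{l+1}=R_l-L^4r_l\ge\frac12$, and (i) and (ii) refer to balls contained in $B_{R_l}$. The step from $l$ to $l+1$ only involves points within distance $3L^3r_l$ of $B_{R_{l+1}}$, so we do not mention this restriction again.

Take $X_0=U_0=U$. Let $\chi_0$ be a cutoff that equals one on $\{d_g(x_0,\cdot)\le2D\}$ and has bounded support. Its defect vanishes, and (i) holds if $r_0$ is a sufficiently small power of $L^{-1}$.

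Suppose that generation $l$ is given, and use its units. Let $W_l$ be the convolution of $\psi$ with a fixed mollifier supported in the unit ball, computed in lifted balls. Set $W_l=1$ at distance more than one from $\supp\chi_l$. By (i) and Lemma \ref{ball}(a), the function $W_l$ satisfies the hypotheses of Lemma \ref{flat}, and $\Delta W_l\le C\eta$. For a small $\delta_0(n)$ put
$$Y=\{W_l<s\},\qquad Y'=\{W_l<\delta_0s\}.$$
Thus
\begin{equation}\label{inj}
F\text{ is injective on the components of $Y$ over balls of radius }100L.
\end{equation}

\begin{lemma}\label{step}
There is a generation $l+1$ satisfying \textup{(i)} and \textup{(ii)}, with $\chi_{l+1}=\chi_l$ on $U_l\cap\{W_l\le\delta_0s/4\}$.
\end{lemma}
\begin{proof}
\emph{The domain.} For $\xi\in Y'$, let $\mathcal C_\xi$ be the component containing $\xi$ of the part of $Y$ over $B_{30L}(F(\xi))$. By \eqref{inj} we may view $W_l|_{\mathcal C_\xi}$ as a function on a subset of this ball. Extend it by the constant $s$. Since points of $Y$ are centers of lifted unit balls, the extension is continuous, and its Laplacian is at most $C\eta$ in the weak sense. By the mean value inequality, $F(\mathcal C_\xi)$ covers all but a fraction $2\delta_0$ of the ball. We fix $\delta_0$ so small that $F(\mathcal C_\xi)$ and $F(\mathcal C_{\xi'})$ meet whenever $|F(\xi)-F(\xi')|<40L$.

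Take a copy $\mathcal B_\xi$ of $B_{20L}(F(\xi))$ for each $\xi\in Y'$. If $\mathcal C_\xi\cap\mathcal C_{\xi'}\ne\emptyset$, glue $\mathcal B_\xi$ to $\mathcal B_{\xi'}$ along the whole intersection of the two Euclidean balls. This relation is transitive. Indeed, suppose that a point $z$ of $\mathcal B_{\xi'}$ is glued to both $\mathcal B_\xi$ and $\mathcal B_{\xi''}$. Then $\mathcal C_\xi$ and $\mathcal C_{\xi''}$ lie in one component of $Y$ over $B_{100L}(z)$. Their images meet, so by \eqref{inj} they meet. As two balls are glued along all of their intersection or not at all, the quotient is a Hausdorff Riemann domain $X_{l+1}$.

Send $\xi\in Y'$ to the center of $\mathcal B_\xi$. This map is continuous, commutes with $F$, and is injective by \eqref{inj}. So it is an open embedding. Put $U_{l+1}=U_l\cap Y'$ and $\chi_{l+1}=\chi_l\,\theta(W_l)$. Here $\theta=1$ on $[0,\delta_0s/4]$, $\theta=0$ on $[\delta_0s/2,1]$, and $|\theta'|\le C/s$. Then (i) holds.

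\emph{The defect.} Let $\mathfrak d_l$ and $\mathfrak d_{l+1}$ be the defects, each in its own units. With $u$ in the units of generation $l$,
\begin{equation}\label{defect}
\mathfrak d_{l+1}\le L^{1-m\frac{n-2}2}\big(\mathfrak d_l+Cs^{-1}\chi_lu^{-m}\mathbf 1_{\{\delta_0s/4\le W_l\le\delta_0s/2\}}\big).
\end{equation}
By (ii) and Lemma \ref{ball}(b), the bracket has $L^p$ norm at most $Cs^{-m-1}$ on each ball of radius $cs$ in $X_l$ centered in $Y'$.

Let $\mathcal B$ be a lifted ball of radius $10L$ in $X_{l+1}$ containing a point $\xi\in Y'$. Then $\mathcal B\subset\mathcal B_\xi$. So $\mathcal B\cap Y'$ and its $cs$-neighborhood in $X_l$ lie in a single component of $Y$ over $B_{100L}(F(\xi))$. By \eqref{inj} and volume comparison, $\mathcal B\cap Y'$ is covered by $C(L/s)^n$ balls of the above kind. Combining this with \eqref{defect}, \eqref{room} and \eqref{const},
$$\|\mathfrak d_{l+1}\|_{L^p(\mathcal B)}\le C(L/s)^{1+n/p}\big(L^{-\frac{n-2}2}s^{-1}\big)^m\le CL^{n^2-m/5}\le\eta .$$
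This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Put $c(n)=100Lr_*$. Let $\Gamma$ be a path in $F^{-1}(B_{c(n)})$ whose endpoints have the same image. We must show that they coincide. Cover $\Gamma$ by a compact set $\mathcal N\subset U$ that is a finite union of closed lifted balls over $B_{1/4}$, all of one radius $r_\Gamma<1$. We choose $T$ large in terms of $n$, $r_\Gamma$ and $\sup_{\mathcal N}u_0$. Then we choose $D$ so large that also $u=u_0$ on $\mathcal N$. Finally we choose $r_0$ and construct the generations.

We claim that $\chi_l=1$ and $W_l\le\delta_0s/4$ on $\mathcal N$ for all $l$. Clearly $\chi_0=1$ on $\mathcal N$. Suppose that $\chi_l=1$ on $\mathcal N$, and use the units of generation $l$. The lifted unit ball in $X_l$ about any point of $\mathcal N$ contains a ball of radius at least $r_\Gamma/2$ inside $\mathcal N$. There $u\le T^{-1}\sup_{\mathcal N}u_0$. By Lemma \ref{ball}(c), $W_l\le\delta_0s/4$ on $\mathcal N$ if $T$ is large, and this condition on $T$ does not involve $l$, $D$ or $r_0$. Hence $\chi_{l+1}=1$ on $\mathcal N$, which proves the claim.

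In the last generation, $\Gamma$ lies in $U_l\cap\{W_l<s\}$ over a ball of radius $100Lr_*$. By \eqref{inj} its endpoints coincide in $X_l$. As $U_l$ is embedded in $X_l$, they coincide in $U$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\eps$ as in Propositions \ref{thin} and \ref{local}, and choose $K$ so that $(*)$ holds about every point of $N$. Then $N$ is covered by coordinate balls $B$ with the following property. Each component $\Omega$ of $f^{-1}(B)$ is mapped injectively onto the complement of a relatively closed subset of $B$ of dimension at most $\frac{n-2}2+\delta<n-1$.

Such a subset has empty interior and does not disconnect any connected open set $V\subset B$. So the components of $f^{-1}(V)$ are exactly the sets $\Omega\cap f^{-1}(V)$. Take one copy of $B$ for each pair $(B,\Omega)$. Glue the copies $(B,\Omega)$ and $(B',\Omega')$ over a component $V$ of $B\cap B'$ whenever $\Omega\cap f^{-1}(V)=\Omega'\cap f^{-1}(V)$. These identifications are bijections between the sheets over $B$ and $B'$, and they are compatible on triple overlaps. They define a covering space $\hat N\to N$ containing $M$ as a dense open subset. Hence $\hat N$ is connected, and \eqref{dim} holds.

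If $i\le n-1-\lfloor n/2\rfloor$, then $i+1+\dim_H(\hat N\setminus M)<n$. By general position, as in \cite[Section 3.4]{BZ}, spheres and discs of dimension at most $i+1$ can be pushed off the closed set $\hat N\setminus M$. So $\pi_i(M)\cong\pi_i(\hat N)$, and the remaining assertions follow.
\end{proof}

If $n=3$ and $f$ is injective, Proposition \ref{thin} applies on every small ball that meets $f(M)$. Thus the closure of $f(M)$ is open, hence equal to $N$. This gives the estimate stated in Remark \ref{limits}.

\begin{proof}[Proof of Corollaries \ref{corA} and \ref{corB}]
Lift the complete metric to the universal cover $\tilde M$. Apply Theorem \ref{main} to the developing map into $\mathbb S^n$ or $\R^n$, respectively. This proves Corollary \ref{corA}. In Corollary \ref{corB}, each lift of the Euclidean end is mapped onto the exterior of a ball. Any two such exteriors meet, so injectivity allows only one lift. Hence $\tilde M=M$, and the omitted set is compact.
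\end{proof}

\appendix
\section{The backward heat estimate}\label{app}

We prove \eqref{bwd}. Assume $\|F_1\|_Y+\|F_0\|_{Y_0}\le1$, and extend $F_0,F_1$ by zero for $t>1$. The bounds defining the norms then hold for all $r>0$, up to a constant. With $k_t$ the kernel of $e^{tb\Delta}$,
$$w(t)=-\int_t^\infty k_{t'-t}*(\Div F_1+F_0)(t')\,dt'.$$
By scaling and translation it suffices to bound $\nabla w$ in $L^2(Q_1)$ and $L^{n+4}(Q_1^+)$, and the mean oscillation of $w(0)$ on $B_1$. We split the sources according to the cylinder $Q=B_2\times(0,2)$.

Suppose first that the sources vanish on $Q$. On $Q_{2^i}$, the $L^1$ norms of $F_0$ and $F_1$ are at most $C2^{in}$ and $C2^{i(n+1)}$. At parabolic distance $2^i$ we have $|\nabla^jk|\le C2^{-i(n+j)}$. Summing over $i$ gives $|\nabla w|\le C$ on $\overline{Q_1}$, which suffices.

Suppose next that the sources are supported in $Q$. The energy identity reads
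$$\tfrac12\|w(0)\|_{L^2}^2+b\iint|\nabla w|^2=\iint\big(F_1\cdot\nabla w-F_0w\big).$$
If $F_0=0$, this bounds the left side. If $F_1=0$, Fubini's theorem gives $-\iint F_0w=\iint F_0\beta$, where $(\partial_t-b\Delta)\beta=F_0$ and $\beta(0)=0$. By \eqref{fwd}, $|\beta|\le C$ on $Q$, so the left side is again bounded. Finally, $w|_{Q_1^+}$ depends only on the sources in $B_2\times(\frac12,2)$. There $F_1$ is bounded in $L^{n+4}$ and $F_0$ in $L^{(n+4)/2}$. The parabolic Calder\'on--Zygmund inequality handles $F_1$. Young's inequality handles $F_0$, since $\nabla k\in L^{(n+4)/(n+3)}(\R^n\times(0,2))$. \qed

\begin{thebibliography}{99}
\bibitem{Bam} R.~H. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016), 325--337.
\bibitem{Bi} Y. Bi, \emph{Mass-capacity rigidity for asymptotically flat manifolds with arbitrary ends}, arXiv:2609.08579.
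\bibitem{BZ} Y. Bi and J. Zhu, \emph{Mass-capacity inequality modeled on conformally flat manifolds}, arXiv preprint, November 2025.
\bibitem{BG} E. Bombieri and E. Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. 15 (1972), 24--46.
\bibitem{CL} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024), 707--740.
\bibitem{G1} M. Gromov, \emph{Hyperbolic manifolds, groups and actions}, in Riemann Surfaces and Related Topics, Ann. of Math. Stud. 97, Princeton, 1981, 183--213.
\bibitem{G2} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014), 1109--1156.
\bibitem{Kar} A.~L. Karakhanyan, \emph{Singular Yamabe problem for scalar flat metrics on the sphere}, Manuscripta Math. 174 (2024).
\bibitem{KL} H. Koch and T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012), 209--235.
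\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, \emph{The positive mass theorem with arbitrary ends}, J. Differential Geom. 128 (2024), 257--293.
\bibitem{MQ} S. Ma and J. Qing, \emph{On Huber's type theorems in general dimensions}, arXiv:2012.01621.
\bibitem{RW} N.~M.~K. Ross and T. Wiseman, \emph{`Forward-backward' flows and integration cycles for semiclassical Euclidean gravity}, arXiv:2611.21717.
\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-Type Inequalities}, Cambridge University Press, 2002.
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988), 47--71.
\bibitem{SW} E.~M. Stein and G. Weiss, \emph{On the theory of harmonic functions of several variables. I}, Acta Math. 103 (1960), 25--62.
\bibitem{Z} V.~A. Zorich, \emph{A theorem of M.~A. Lavrent'ev on quasiconformal space maps}, Mat. Sb. 74 (1967), 417--433.
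\end{thebibliography}
\end{document}
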